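# Multiple zeta values of weight n have depth at most (n+1)/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every multiple zeta value of weight $n$ is a rational linear combination of multiple zeta values of weight $n$ and depth at most $(n+1)/3$. This is the bound predicted by the Broadhurst–Kreimer conjecture, and it is optimal for motivic multiple zeta values. The proof uses the 3-adic Galois action on the fundamental groupoid of $\mathbf P^1\setminus\{0,1,\infty\}$ to describe all motivic relations modulo 3 by two explicit operators on words.

## 1. Introduction

For positive integers $k_1,\dots,k_d$ with $k_1\ge2$, the multiple zeta value (MZV)
$$\zeta(k_1,\dots,k_d)=\sum_{n_1>\dots>n_d\ge1}n_1^{-k_1}\cdots n_d^{-k_d}$$
has *weight* $k_1+\dots+k_d$ and *depth* $d$. The cyclic sum formula of Hoffman and Ohno [HO] lowers the depth of certain sums of MZVs by one. We determine how far the depth can be lowered for all MZVs of a given weight.

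Let $\mathcal H_n$ be the space of motivic MZVs $\zeta^{\mathfrak m}(\mathbf k)$ of weight $n$. Let $D_d\mathcal H_n$ be the span of those of depth at most $d$. Every relation among motivic MZVs holds for the real numbers $\zeta(\mathbf k)$. The conjecture of Broadhurst and Kreimer [BK], in Brown's motivic form [B3], is
$$\sum_{n,d}\dim(\mathrm{gr}^D_d\mathcal H_n)\,t^ns^d=\frac{1+\mathbb E s}{1-\mathbb Os+\mathbb Ss^2-\mathbb Ss^4},\tag{BK}$$
where
$$\mathbb E=\frac{t^2}{1-t^2},\qquad \mathbb O=\frac{t^3}{1-t^2},\qquad \mathbb S=\frac{t^{12}}{(1-t^4)(1-t^6)}.$$
Every monomial $t^ns^d$ on the right satisfies $n\ge 3d-1$. So (BK) predicts that depth $(n+1)/3$ always suffices.

**Previous results.** Define $d_n$ by $\sum d_nt^n=1/(1-t^2-t^3)$.

- The upper bound $d_n$ for the dimension in weight $n$ is due to Deligne–Goncharov [DG] and Terasoma [T].
- Brown [B1] proved that the $\zeta^{\mathfrak m}(\mathbf k)$ with all $k_i\in\{2,3\}$ form a basis of $\mathcal H_n$. Hirose [H] showed that expansions in this basis have odd denominators.
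- Brown's basis, like the duality relation, gives depth at most $n/2$. To my knowledge, no bound $cn+O(1)$ with $c<1/2$ was known.
- Exact results on (BK) concern depth at most 3 (see [G, B3, L]) or bounded weight. Naef and Willwacher [NW] verified its Lie algebra form through weight 29.

**New results.**

**Theorem 1.** *For every $n\ge2$ there is a set of $d_n$ indices $\mathbf k$ of weight $n$, each of depth at most $(n+1)/3$ and with all entries in $\{2,\dots,8\}$, such that the $\zeta^{\mathfrak m}(\mathbf k)$ form a basis of $\mathcal H_n$. Every motivic or real MZV of weight $n$ is a linear combination of the corresponding values, with rational coefficients whose denominators are prime to 3.*

*The bound is optimal: $D_d\mathcal H_n=\mathcal H_n$ if and only if $d\ge\lfloor (n+1)/3\rfloor$.*

We also obtain a bound in every weight and depth. Define $b_{n,d}$ by
$$\sum_{n,d} b_{n,d}\,t^ns^d=\frac{1+(t^2+t^4)s}{1-(t^3+t^5+t^7)s-t^6s^2}.\tag{1}$$

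**Theorem 2.** *For all $n$ and $d$ we have $\dim(\mathcal H_n/D_d\mathcal H_n)\le\sum_{j>d}b_{n,j}$. The same bound holds for real MZVs.*

**Corollary 3.** *(a) Every nonzero element of weight $n$ in the motivic Lie algebra $\mathfrak g^{\mathfrak m}\subset\mathrm{Lie}(x,y)$ contains a word with at most $n/3$ letters $y$.*

*(b) The dimension of $\mathrm{gr}^D_d\mathcal H_{3d}$ is at least the value predicted by (BK), and at most the Fibonacci number $F_{d+1}$.*

The last result combines our method with the recent proof of the Deligne–Drinfeld conjecture [O, W, H]. Nothing else in the paper depends on that proof.

**Corollary 4.** *The natural homomorphism from $\mathrm{Gal}(\overline{\mathbf Q}/\mathbf Q)$ to the pro-3 Grothendieck–Teichmüller group is surjective.*

We do not prove the full formula (BK). The optimality in Theorem 1 is asserted only for motivic MZVs, since for real MZVs it is an open transcendence problem.

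**Method.** Galois elements give 3-integral linear forms on $\mathcal H_n$ (§2). Modulo 3 these are generated by two operators $\Theta$ and $S$, of weights 2 and 3. On indices without entries equal to 1, the cube $\Theta^3$ is multiplication by a single commutator of weight 6 and depth 2 (§3). This produces the ratio $1/3$. A freeness theorem (§4) then shows that the terms of lowest depth never cancel.

Reduction modulo a small prime goes back in this subject to Deligne [D2] and Brown [B1]. Raising the weight by $p-1$ with the cyclotomic character is an idea of Ihara and Sharifi (see [S]). Willwacher [W] gives a description by two generators modulo 2. Indices without 1's are studied in [HMSW].

## 2. Linear forms from the Galois action

The *weight* of a word in $x,y$ is its length, and its *depth* is its number of letters $y$. Put
$$z_k=x^{k-1}y,\qquad C=[x,y],\qquad \psi=[x+y,C].$$

### 2.1. Motivic facts

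We use the following standard results [D1, DG, B1, B2].

Consider paths in $\mathbf P^1\setminus\{0,1,\infty\}$ from the standard tangential base point at 0 to the one at 1. Paths are composed from right to left, and $p$ denotes the straight path. The completed linear span of these paths is the Betti realization of a pro-object $\Pi$ of mixed Tate motives over $\mathbf Z$. Its weight filtration is the filtration by powers of the augmentation ideal. Its graded pieces are $(\mathbf Q(1)x\oplus\mathbf Q(1)y)^{\otimes n}$.

A word $w$ defines an iterated integral in the forms $dz/z$ and $dz/(z-1)$, and hence a linear form on $\Pi_{\rm dR}$. Let $I^{\mathfrak m}(w)$ be the motivic period, or matrix coefficient, attached to $w$ and $p$. Then
$$\zeta^{\mathfrak m}(k_1,\dots,k_d)=(-1)^dI^{\mathfrak m}(z_{k_1}\cdots z_{k_d}).$$
The $I^{\mathfrak m}(w)$ of weight $n$ span $\mathcal H_n$, and
$$\dim\mathcal H_n\le d_n.\tag{2}$$

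We identify $\mathrm{Hom}_{\mathbf Q}(\mathcal H_n,\mathbf Q_3)$ with
$$V_n=\Big\{\sum_{|w|=n}\ell(I^{\mathfrak m}(w))\,w\ :\ \ell\in\mathrm{Hom}_{\mathbf Q}(\mathcal H_n,\mathbf Q_3)\Big\}\subset\mathbf Q_3\langle x,y\rangle .$$

### 2.2. Galois facts

For the following results see Ihara [I].

Let $F$ be the free pro-3 group on the loops $X,Y$ around 0 and 1. Embed $\mathbf Z_3[[F]]$ in $\mathbf Q_3\langle\langle x,y\rangle\rangle$ by $X=e^x$, $Y=e^y$. Let $\chi:G_{\mathbf Q}\to\mathbf Z_3^\times$ be the cyclotomic character, which is surjective.

For $\sigma\in G_{\mathbf Q}$ write $\sigma(p)=pf_\sigma$. Then $f_\sigma$ lies in the closed commutator subgroup of $F$. On the 3-adic realization $p\,\mathbf Q_3\langle\langle x,y\rangle\rangle$ of $\Pi$, the element $\sigma$ acts by $p\Phi\mapsto p\,\rho(\sigma)\Phi$, where
$$\rho(\sigma)\Phi=f_\sigma\cdot\Phi\big(\chi(\sigma)x,\ \chi(\sigma)f_\sigma^{-1}yf_\sigma\big).\tag{3}$$

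We need three facts about $f_\sigma$.

**(G1)** Complex conjugation $c$ has $\chi(c)=-1$ and $f_c=1$.

**(G2)** $f_\sigma=1+\frac{\chi(\sigma)^2-1}{24}\,C+(\text{weight}\ge3)$.

The sign matters, so we recall the derivation. The series
$$\log(e^{x/2}e^ye^{x/2})=x+y-\tfrac1{24}\psi-\tfrac1{24}[y,C]+\cdots$$
is the logarithm of a loop around $\infty$. Hence $\sigma$ sends it to a conjugate of $\chi(\sigma)$ times itself. A conjugation that creates no term of weight 2 changes the term of weight 3 by a multiple of $\psi$. If $f_\sigma=1+aC+\cdots$, comparing coefficients of $[y,C]$ therefore gives $a-\chi(\sigma)^2/24=-1/24$.

**(G3)** There is $\tau\in G_{\mathbf Q}$ with $\chi(\tau)=1$ and $f_\tau=1+\kappa\psi+(\text{weight}\ge4)$, where $\kappa\in\mathbf Z_3^\times$.

Indeed, let $\chi(\sigma)=1$. Then (G2) and the relation $f_\sigma(X,Y)f_\sigma(Y,X)=1$ give $f_\sigma=1+\kappa(\sigma)\psi+\cdots$. By the formula of Anderson, Coleman, Deligne and Ihara–Kaneko–Yukinari [I, §6], $\kappa$ is a 3-adic unit times the Soulé character of weight 3. Modulo 3, that character is the Kummer character of
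$$(1-\omega)(1-\omega^2)^4=3(1-\omega^2)^3,\qquad\omega=e^{2\pi i/3}.$$
It is nonzero because 3 is not a cube in the abelian field $\mathbf Q(\mu_{3^\infty})$.

### 2.3. Leading terms

Let $\mathcal M\subset\mathbf Z_3[[F]]$ be the $\mathbf Z_3$-span of all $f_\sigma=\rho(\sigma)1$. It is stable under $\rho$. Let $M_n$ be the set of weight $n$ parts of those elements of $\mathcal M$ that have no terms of weight less than $n$.

**Lemma 5.** *We have $1\in M_0$ and $M_n\subset V_n\cap\mathbf Z_3\langle x,y\rangle$.*

*Proof.* The first claim is clear. Leading terms are integral because $\mathbf Z_3[[F]]=\mathbf Z_3\langle\langle X-1,Y-1\rangle\rangle$.

Let $\Pi'\subset\Pi$ be the smallest subobject whose Betti realization contains $p$. By Tannakian duality, $\sum c_wI^{\mathfrak m}(w)$ vanishes exactly when $\sum c_ww$ annihilates $\Pi'_{\rm dR}$. So $V_n$ is the subspace of the span of words of weight $n$ defined by $\mathrm{gr}^W_{-2n}\Pi'$. This subspace is the same in every realization, since $\mathrm{gr}^W_{-2n}\Pi$ is a sum of copies of $\mathbf Q(n)$.

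The 3-adic realization of $\Pi'$ contains $p$ and is Galois stable, so it contains $p\mathcal M$. Taking leading terms gives $M_n\subset V_n$. ∎

Let $P$ be the derivation with $P(x)=x^3$ and $P(y)=y^3$. For a Lie polynomial $g$, define the Ihara action by
$$g\circ\varphi=g\varphi+D_g\varphi=\varphi g+D'_g\varphi .$$
Here $D_g$ and $D'_g$ are the derivations given by
$$D_gx=0,\quad D_gy=[y,g],\qquad D'_gx=[g,x],\quad D'_gy=0 .$$
Put
$$\Theta\varphi=P\varphi+C\circ\varphi,\qquad S\varphi=\psi\circ\varphi .$$

**Lemma 6.** *If $\varphi\in M_n$, then $S\varphi\in M_{n+3}$, and $\Theta\varphi$ is congruent modulo 3 to an element of $M_{n+2}$.*

*Proof.* Choose $\Phi=\varphi+(\text{weight}>n)$ in $\mathcal M$. By (3) and (G3),
$$\rho(\tau)\Phi-\Phi=\kappa S\varphi+(\text{weight}>n+3).$$
This proves the first claim.

For the second, replace $\Phi$ by $\frac12(\Phi+(-1)^n\rho(c)\Phi)$. By (G1), $\Phi$ now has only terms of weight $\equiv n \pmod 2$. Since 2 is a unit, $\mathbf Z_3[[F]]=\mathbf Z_3\langle\langle\sinh x,\sinh y\rangle\rangle$. Hence there is an *integral* polynomial $\varphi'$ of weight $n+2$ with
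$$\Phi=\varphi(\sinh x,\sinh y)+\varphi'(\sinh x,\sinh y)+\cdots=\varphi+\big(\tfrac16P\varphi+\varphi'\big)+(\text{weight}\ge n+4).$$

Take $\gamma\in G_{\mathbf Q}$ with $\chi(\gamma)=4$. By (3) and (G2), the element $4^{-n}\rho(\gamma)\Phi-\Phi$ of $\mathcal M$ has no terms of weight less than $n+2$. Its part of weight $n+2$ is
$$15\big(\tfrac16P\varphi+\varphi'\big)+\tfrac{15}{24}\,C\circ\varphi=\tfrac52P\varphi+\tfrac58\,C\circ\varphi+15\varphi' .$$
This is congruent to $\Theta\varphi$ modulo 3. ∎

## 3. The two operators modulo 3

In §§3–4 the ground field is $\mathbf F_3$. Let
$$B=\mathbf F_3\langle z_2,\dots,z_8\rangle ,$$
with the convention that $z_k=0$ in $B$ for $k>8$. The depth of a word in $B$ is its number of letters $z_k$. Let $\pi:\mathbf F_3\langle x,y\rangle\to B$ be the linear map that fixes all products of $z_2,\dots,z_8$, including 1, and kills all other words. Write $L_u$ for left multiplication by $u$.

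**Lemma 7.** *The operators $P$, $\Theta$ and $S$ descend through $\pi$. On $B$ we have*
$$\Theta u=uz_2+\theta u,\qquad Su=z_3u+s_3u,$$
*where $P,\theta,s_3$ are the derivations*
$$Pz_k=(k-1)z_{k+2},\qquad\theta z_k=Pz_k+z_2z_k+z_kz_2,\qquad s_3z_k=[z_2,z_{k+1}].$$

*Proof.* First retain all $z_k$ with $k\ge2$. The kernel of $\pi$ is then spanned by the words that begin with $y$, end with $x$, or contain $y^2$. It is stable under $P$. It is also stable under $g\circ$, because
$$g\circ(y\varphi)=y(g\circ\varphi),\qquad g\circ(\varphi x)=(g\circ\varphi)x,\qquad D'_gy=0 .$$

The map $\pi$ is multiplicative on words ending in $y$. So for a product $u$ of letters $z_k$ we have $\pi(g\circ u)=u\,\pi(g)+d_gu$, where $d_g$ is the derivation with $d_gz_k=\pi([g,x^{k-1}]y)$.

For $g=C=xy-yx$ this gives $\pi(g)=z_2$ and $d_gz_k=z_2z_k+z_kz_2$.

For $g=\psi=x^2y-2xyx+yx^2-xy^2+2yxy-y^2x$ it gives $\pi(g)=z_3$ and
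$$d_gz_k=[z_3,z_k]-2[z_2,z_{k+1}].$$

These are the stated formulas. They preserve the ideal generated by the $z_k$ with $k>8$. ∎

For example, $\Theta S(1)=-z_5+z_2z_3-z_3z_2$. This is the linear form with values $1,1,-1$ on $\zeta(5),\zeta(2,3),\zeta(3,2)$. Modulo 3 it satisfies the known relation $5\zeta(5)=6\zeta(2,3)+4\zeta(3,2)$.

**Lemma 8.** *Put $\xi=[z_2,z_4]$. Then $\Theta(1)=z_2$, $\Theta^2(1)=z_4$, and $\Theta^3=L_\xi$ on $B$.*

*Proof.* We have $\Theta(1)=z_2$, and
$$\Theta z_2=z_4+3z_2^2=z_4,\qquad\Theta z_4=3z_6+z_2z_4+2z_4z_2=\xi .$$

Let $\Theta'v=z_2v+\theta v$. This is the conjugate of $\Theta$ by reversal of words in the $z_k$, so $\Theta'^3(1)=-\xi$. For $z$ in the span of the letters,
$$\theta(uzv)=(\Theta u)\,z\,v+u\,(Pz)\,v+u\,z\,(\Theta'v).$$
The three operators on the right act on different factors of $u\otimes z\otimes v$, so they commute. In characteristic 3 the cube of their sum is the sum of their cubes. Moreover
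$$P^3z_k=(k-1)(k+1)(k+3)z_{k+6}=0 .$$
Taking $u=v=1$ gives $\theta^3z=[\xi,z]$. Since $\theta^3$ is a derivation, $\theta^3=\operatorname{ad}\xi$.

Finally, $\Theta(uv)=(\theta u)v+u(\Theta v)$. The same argument gives $\Theta^3u=\theta^3u+u\,\Theta^3(1)=\xi u$. ∎

Put $S_3=S$, $S_5=[\Theta,S_3]$ and $S_7=[\Theta,S_5]$. On $B$, the operator $P$ preserves depth, while $\Theta-P$ and $S$ raise it by exactly one. Therefore
$$S_j=A_j+(\text{terms raising the depth by at least }2),\tag{4}$$
where $A_3=S$, $A_5=[P,A_3]$ and $A_7=[P,A_5]$ raise the depth by exactly one.

By Lemma 7, $A_j=L_{a_j}+s_j$, with elements $a_j$ and derivations $s_j$ given by
$$\begin{aligned}
a_3&=z_3,& s_3z_k&=[z_2,z_{k+1}],\\
a_5&=-z_5,& s_5z_k&=[z_4,z_{k+1}]+[z_2,z_{k+3}],\\
a_7&=-z_7,& s_7z_k&=-[z_4,z_{k+3}].
\end{aligned}\tag{5}$$

## 4. Freeness of the leading terms

**Proposition 9.** *The elements $u(A_3,A_5,A_7,L_\xi)\,v$ of $B$ are linearly independent, as $u$ runs over all words in four noncommuting symbols and $v$ runs over $\{1,z_2,z_4\}$.*

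We first study the commutators of $L_\xi$ with the $A_j$. We have $[A_j,L_u]=L_{\partial_ju}$, where
$$\partial_j=\operatorname{ad}a_j+s_j .$$
For $\mathbf j=(j_1,\dots,j_m)\in\{3,5,7\}^m$ with $m\ge 0$, put $\xi_{\mathbf j}=\partial_{j_m}\cdots\partial_{j_1}\xi$.

Call the letters $z_2,z_4$ *light*, the letters $z_3,z_5,z_7$ *odd*, and the letters $z_6,z_8$ *heavy*. Let $J$ be the ideal generated by the light letters. Thus $J^r$ is spanned by the words with at least $r$ light letters.

**Lemma 10.** *The $\xi_{\mathbf j}$ lie in $J^2$ and are linearly independent modulo $J^4$.*

*Proof.* By (5), each term of $\partial_j$ does one of the following to a word:

1. It adds an odd letter at one end.
2. It replaces a light letter by a light and an odd letter.
3. It replaces an odd letter by a light and a heavy letter, or by two light letters.
4. It replaces a heavy letter by a light and an odd letter.

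By induction $\xi_{\mathbf j}\in J^2$, and:

$(*)$ Each word of $\xi_{\mathbf j}$ outside $J^4$ has either two light letters and no heavy letter, or three light letters and one heavy letter.

Since $\xi_{\mathbf j}$ has depth $m+2$, we may fix $m$. The case $m=0$ is clear. Define
$$R_3z_k=z_2z_{k+1},\qquad R_5z_k=z_4z_{k+1}+z_2z_{k+3},\qquad R_7z_k=-z_4z_{k+3},$$
so that $s_jz_k$ is $R_jz_k$ minus its reversal. We abbreviate $z_2z_4z_3$ to $(243)$, and so on.

*The case $m=1$.* The words of $\partial_i\xi$ that end in an odd letter sum to $T_i=z_2R_iz_4-z_4R_iz_2-\xi a_i$. Explicitly,
$$\begin{aligned}
T_3&=(225)-(243),\\
T_5&=(227)-(245)+(425)-(443),\\
T_7&=(445)-(427).
\end{aligned}$$
These are linearly independent.

For $m\ge2$, call a word *special* if it consists of three light letters, then $m-2$ odd letters, then one heavy letter. Let $\operatorname{sp}$ be the projection onto special words. It kills $J^4$, so it suffices to show that the $\operatorname{sp}(\xi_{\mathbf j})$ are independent.

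*The case $m=2$.* A special word arises only from step 3, applied to a final odd letter. So $\operatorname{sp}(\partial_j\partial_i\xi)$ is obtained by applying $R_j$ to the last letter in $T_i$ and discarding the words that end in $z_4$. The results are:

| $(i,j)$ | weight | $\operatorname{sp}(\partial_j\partial_i\xi)$ |
|---|---|---|
| $(3,3)$ | 12 | $(2226)$ |
| $(3,5)$ | 14 | $(2246)+(2228)-(2426)$ |
| $(5,3)$ | 14 | $(4226)+(2228)-(2426)$ |
| $(3,7)$ | 16 | $(2446)-(2248)$ |
| $(7,3)$ | 16 | $(4426)-(4228)$ |
| $(5,5)$ | 16 | $(4246)+(2248)+(4228)-(2446)-(2428)-(4426)$ |
| $(5,7)$ | 18 | $(2448)+(4446)-(4248)$ |
| $(7,5)$ | 18 | $(4428)+(4446)-(4248)$ |
| $(7,7)$ | 20 | $-(4448)$ |

The first word of each row occurs in no earlier row. Hence the nine rows are independent.

*The case $m\ge3$.* Consider how the last operator $\partial_{j_m}$ can produce a special word. Step 1 is impossible, since neither end of the word is odd. Step 3 cannot have created the heavy letter, since its only neighbour is odd. Creating two light letters by step 3, or using step 4, would require a source word excluded by $(*)$.

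So step 2 was used. The only place where a light letter is adjacent to an odd letter is at positions 3 and 4. Consequently $\operatorname{sp}(\xi_{j_1,\dots,j_m})$ is obtained from $\operatorname{sp}(\xi_{j_1,\dots,j_{m-1}})$ by applying $R_{j_m}$ to the third letter.

The six elements $R_jz_e$, with $j\in\{3,5,7\}$ and $e\in\{2,4\}$, are
$$(23),\quad(25),\quad(43)+(25),\quad(45)+(27),\quad-(45),\quad-(47).$$
They are linearly independent. A linear relation among the $\operatorname{sp}(\xi_{j_1,\dots,j_m})$ therefore gives, for each value of $j_m$, a relation with the same coefficients among the $\operatorname{sp}(\xi_{j_1,\dots,j_{m-1}})$. By induction all the coefficients vanish. ∎

*Proof of Proposition 9.* Let $\mathfrak l\subset B$ be the free Lie algebra on $z_2,\dots,z_8$, so that $B=U(\mathfrak l)$. Let $\mathfrak f$ be the free Lie algebra on symbols $\alpha_3,\alpha_5,\alpha_7,\beta$ of weights $3,5,7,6$. It acts on $B$ through $A_3,A_5,A_7,L_\xi$.

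Every $f\in\mathfrak f$ acts as $L_{w(f)}$ plus a derivation preserving $\mathfrak l$, where $w(f)=f\cdot1\in\mathfrak l$. This is true for the generators and is preserved by brackets. We claim that $w:\mathfrak f\to\mathfrak l$ is injective.

By Lazard elimination [R], $\mathfrak f=\mathfrak a\oplus\mathfrak n$. Here $\mathfrak a$ is free on the $\alpha_j$, and the ideal $\mathfrak n$ is free on the elements $\operatorname{ad}\alpha_{j_m}\cdots\operatorname{ad}\alpha_{j_1}\beta$. These elements act as $L_{\xi_{\mathbf j}}$. Thus $w|_{\mathfrak n}$ is a Lie homomorphism onto the graded subalgebra $\mathfrak h\subset\mathfrak l$ generated by the $\xi_{\mathbf j}$.

We have $\mathfrak h\subset J^2$, and hence $[\mathfrak h,\mathfrak h]\subset J^4$. By Lemma 10 the $\xi_{\mathbf j}$ give a basis of $\mathfrak h/[\mathfrak h,\mathfrak h]$. By the Shirshov–Witt theorem [R, Theorem 2.5], which holds over any field, $\mathfrak h$ is free. A positively graded free Lie algebra is freely generated by any homogeneous lift of a basis of its abelianization. So $w|_{\mathfrak n}$ is injective, with image in $J$.

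The derivations $s_j$ take values in $J$. Hence $w(f)\equiv f(z_3,-z_5,-z_7)\pmod J$ for $f\in\mathfrak a$, and this is nonzero when $f\ne0$. This proves the claim.

Since $\mathfrak f$ vanishes in weights 2 and 4, the sum $w(\mathfrak f)+\mathbf F_3z_2+\mathbf F_3z_4$ is direct. Now use the Poincaré–Birkhoff–Witt filtration, for which $\operatorname{gr}B=\operatorname{Sym}\mathfrak l$. Derivations of $\mathfrak l$ preserve this filtration. So the symbol of $f_1\cdots f_r\cdot v$ is $w(f_1)\cdots w(f_r)\,v$.

Let $f_1\cdots f_r$ run over the ordered monomials in a basis of $\mathfrak f$, and let $v$ run over $\{1,z_2,z_4\}$. The symbols are then distinct monomials in linearly independent elements of $\mathfrak l$. Hence
$$U(\mathfrak f)\otimes\operatorname{span}(1,z_2,z_4)\longrightarrow B$$
is injective. As $U(\mathfrak f)$ is the free associative algebra on four symbols, the proposition follows. ∎

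## 5. Proofs of the main results### Theorems 1 and 2

For a word $u$ in four symbols and $i\in\{0,1,2\}$, put
$$e(u,i)=u(S_3,S_5,S_7,\Theta^3)\,\Theta^i(1)\in B .$$
Assign the bidegrees $(3,1),(5,1),(7,1),(6,2)$ to the four symbols. Assign the bidegrees $(0,0),(2,1),(4,1)$ to $i=0,1,2$. Let $(n,\delta)$ be the total bidegree of $(u,i)$. Then
$$3\delta\le n+1.\tag{6}$$

By (1), there are $b_{n,\delta}$ pairs of bidegree $(n,\delta)$. The identity
$$(1-t^2-t^3)(1+t^2+t^4)=1-t^3-t^5-t^6-t^7$$
shows that $\sum_\delta b_{n,\delta}=d_n$.

By Lemmas 5–7, there is $\varphi(u,i)\in M_n$ whose reduction modulo 3 projects to $e(u,i)$. By Lemma 8 and (4),
$$e(u,i)=u(A_3,A_5,A_7,L_\xi)\,v_i+(\text{terms of depth}>\delta),$$
where $(v_0,v_1,v_2)=(1,z_2,z_4)$ and the first term has depth exactly $\delta$.

Fix $n$ and $d$. Form the matrix whose rows are the $\varphi(u,i)$ of weight $n$ with $\delta\le d$, and whose columns record their coefficients on the words in $z_2,\dots,z_8$ of weight $n$ and depth at most $d$.

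Its rows are independent modulo 3. Indeed, in a nontrivial relation, the part of depth equal to the least $\delta$ involved would contradict Proposition 9.

Up to the signs of the columns, the entries are values of linear forms on $\mathcal H_n$ at motivic MZVs of depth at most $d$. Therefore
$$\dim D_d\mathcal H_n\ge\sum_{\delta\le d}b_{n,\delta}.$$
Together with (2), this proves Theorem 2. The real case follows by applying the period map.

Now take $d=\lfloor(n+1)/3\rfloor$. By (6) the matrix has $d_n$ rows. Choose $d_n$ columns forming a matrix in $\mathrm{GL}_{d_n}(\mathbf Z_3)$. The corresponding $\zeta^{\mathfrak m}(\mathbf k)$ are independent, so by (2) they form a basis of $\mathcal H_n$.

Expand any motivic MZV of weight $n$ in this basis and apply the $d_n$ linear forms $\varphi(u,i)$. These forms take values in $\mathbf Z_3$ on every motivic MZV. So the coefficients of the expansion lie in $\mathbf Q\cap\mathbf Z_3$. The period map gives the same expansion for real MZVs.

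The $\varphi(u,i)$ form a basis of $V_n$ and are independent modulo 3. We have thus also proved
$$M_n=V_n\cap\mathbf Z_3\langle x,y\rangle.\tag{7}$$

For optimality, write $n=3k+2i$ with $k\ge0$ and $i\in\{0,1,2\}$. Choose $\varphi\in M_{2i}$ congruent to $\Theta^i(1)$ modulo 3. If $i>0$, every word of $\varphi$ contains a $y$, because each $f_\sigma$ becomes 1 on setting $y=0$.

The operator $S$ raises depth by at least one, also in characteristic zero. So every word of $S^k\varphi\in M_n$ has depth at least $\lfloor(n+1)/3\rfloor$. This element is nonzero by Proposition 9. It is therefore a nonzero linear form on $\mathcal H_n$ that kills $D_d\mathcal H_n$ for all $d<\lfloor(n+1)/3\rfloor$. ∎

### Corollary 3

The Lie algebra $\mathfrak g^{\mathfrak m}$ acts on $\Pi_{\rm dR}$ by the operators $g\circ$ [DG, B1]. This action preserves the subobject $\Pi'$, and hence $\bigoplus V_n$.

(a) Let $g\neq0$ have weight $n$, and suppose that all its words have depth at least $d$. Then $g\circ g=g^2+D_gg$ lies in $V_{2n}$. It is nonzero, because $D_gg$ is a Lie polynomial and $g^2$ is not. All its words have depth at least $2d$. Theorem 1 gives $2d\le(2n+1)/3$, so $3d\le n$.

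(b) By Theorem 1, $\mathrm{gr}^D_d\mathcal H_{3d}=\mathcal H_{3d}/D_{d-1}\mathcal H_{3d}$. Theorem 2 bounds its dimension by $b_{3d,d}$. This is the coefficient of $s^d$ in $1/(1-s-s^2)$, namely $F_{d+1}$.

The value predicted by (BK) is the coefficient of $s^d$ in $1/(1-s-s^4)$. By [B1], $\mathfrak g^{\mathfrak m}$ is free on elements $\sigma_3,\sigma_5,\dots$, which we normalize by their terms of depth one. The Ihara–Takao element
$$\{\sigma_3,\sigma_9\}-3\{\sigma_5,\sigma_7\}$$
has weight 12 and depth at least 4 (see [B3]). Together with $\sigma_3$, it generates a free Lie algebra of rank two. By the Poincaré–Birkhoff–Witt argument of §4, the words in these two elements, applied to 1, are linearly independent. Those of weight $3d$ have depth at least $d$, so they give the required number of linear forms on $\mathcal H_{3d}/D_{d-1}\mathcal H_{3d}$. ∎

### Corollary 4

Let $(\lambda,f)\in\mathbf Z_3^\times\times F$ lie in the pro-3 Grothendieck–Teichmüller group. By [B1] and the Deligne–Drinfeld theorem [O, W, H], the pro-algebraic Grothendieck–Teichmüller group is the motivic Galois group of mixed Tate motives over $\mathbf Z$. Hence $pf$ lies in the 3-adic realization of $\Pi'$.

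Suppose that $\Phi\in\mathcal M$ and that $f-\Phi$ has no terms of weight less than $n$. Its part of weight $n$ then lies in $V_n\cap\mathbf Z_3\langle x,y\rangle$, which equals $M_n$ by (7). By induction, $f$ is congruent to an element of $\mathcal M$ modulo every power of the augmentation ideal.

Let $N$ be an open normal subgroup of $F$. The augmentation ideal of $\mathbf F_3[F/N]$ is nilpotent. So in this group algebra, the image of $f$ is a linear combination of images of the $f_\sigma$. Group elements are linearly independent, so $f\equiv f_\sigma\pmod N$ for some $\sigma$. By compactness, $f=f_\sigma$ for some $\sigma\in G_{\mathbf Q}$.

The computation in (G2) also applies to $(\lambda,f)$, and it gives $\lambda=\pm\chi(\sigma)$. Since $f_{\sigma c}=f_\sigma$, the pair $(\lambda,f)$ is the image of $\sigma$ or of $\sigma c$. ∎
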